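\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cU}{{\cal U}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\ba}{{\bf a}}
\newcommand{\Mb}{\overline{\cal M}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}

\title{On the Invariance of Quantum Cohomology \\ Under K-Equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $X$ be a smooth complex projective variety of dimension $m$, with a morphism to a
projective variety $S$. Fix ample divisor classes $\ell_{1}, \ldots, \ell_{s}$ on $S$, where
$s=0$ if $S$ is a point and $s \geq 1$ otherwise. For a curve class $\beta$ on $X$, put
$Q^{\beta} = \prod_{a} Q_{a}^{\ell_{a} \cdot \beta}$. Write $t \in H^{ev}(X; \C)$ as
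$t = t_{2} + t'$, where $t_{2}$ is the component of degree 2, and let $t_{0}$ be the component
of degree 0. The {\it big quantum product} on $H^{*}(X) = H^{*}(X; \C)$ is given in terms of
genus-0 Gromov-Witten invariants by
\begin{equation} \label{eqn:product}
 (a \star b, \, c) = \sum_{\beta, n} \frac{Q^{\beta} e^{t_{2} \cdot \beta}}{n!}
   \langle a, b, c, t', \ldots, t' \rangle_{n+3, \beta}.
\end{equation}
We will show that this series converges when all $|Q_{a}| < 1$ and $t$ lies in a convex
neighborhood $D_{X}$ of the large radius limit. The {\it quantum connection} is
\[ \nabla_{a} = \partial_{a} + z^{-1} a \star, \qquad
   \nabla_{Q_{a} \partial_{Q_{a}}} = Q_{a} \partial_{Q_{a}} + z^{-1} \ell_{a} \star, \qquad
   \nabla_{z \partial_{z}} = z \partial_{z} - z^{-1} E \star + \mu, \]
where $E = c_{1}(X) + \sum_{p} (1-p) t_{2p}$ and $\mu = \frac{1}{2}(\deg - m)$.

To speak of analytic continuation we need the following notion. A {\it chart} consists of a
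complex manifold $M$, a submersion $Q: M \to \C^{s}$ whose zero fiber $D$ is nonempty and
connected, and a $\mathbb{Z}/2$-graded locally free $\cO_{M}[[z]]$-module $\cE$ of finite rank.
The module carries a flat connection $\nabla$ and a flat nondegenerate pairing between its
values at $-z$ and $z$, and we require:
\begin{itemize}
\item[(i)] $\cE$ is preserved by $z^{2} \nabla_{\partial_{z}}$, and by $z \nabla_{\xi}$ for
every vector field $\xi$ tangent to all the divisors $Q_{a}=0$.
\item[(ii)] The map $\xi \mapsto C_{\xi} := z \nabla_{\xi} \bmod z$ identifies $T_{M/\C^{s}}$
with a subbundle of ${\rm End}(\cE/z\cE)$. This subbundle is a unital subalgebra, and it contains
$\cU := -z^{2} \nabla_{\partial_{z}} \bmod z$.
\end{itemize}
The quantum connection and the Poincar\'e pairing define a chart $\cE_{X}$ with $D = D_{X}$.
Its algebra is the even quantum cohomology ring, and $\cU = E \star$. Two charts are
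{\it adjacent} if they have germs, at points of their zero fibers, which are isomorphic over
$\C^{s}$. They are {\it analytic continuations} of each other if they can be joined by a finite
chain of adjacent charts.

Smooth projective varieties $X$ and $X'$ over $S$ are {\it K-equivalent over $S$} if some smooth
projective $W$ has birational $S$-morphisms to both with $K_{W/X} = K_{W/X'}$. Ruan \cite{R}
proposed the following for minimal models, and Wang \cite{W} proposed it in general.

\vspace{6pt}
\noindent {\bf Conjecture A}: {\it K-equivalent varieties have isomorphic quantum cohomology
after analytic continuation.}
\vspace{6pt}

\noindent It was established for flops of threefolds by Li and Ruan \cite{LR}, and for ordinary
flops by Lee, Lin, Qu and Wang \cite{LLW, LLQW}. Coates, Iritani and Jiang \cite{CIJ} treated
toric complete intersections; see \cite{CCL} for a recent toric case. Each of these proofs uses
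an explicit model of the birational map. Our first theorem needs no such model.

\begin{thm} \label{thm:A}
If $X$ and $X'$ are K-equivalent over $S$, then $\cE_{X}$ and $\cE_{X'}$ are analytic
continuations of each other.
\end{thm}
Taking $S$ to be a point, we see that the two families of big quantum rings, together with their
Euler fields, continue into each other. For example, generic semisimplicity is invariant under
K-equivalence.

A sharper conjecture involves descendants. Define $L_{X} = L_{X}(t, Q, z)$ by
\begin{equation} \label{eqn:L}
 (L_{X} a, \, b) = (e^{-t_{2}/z} a, \, b) + \sum_{(\beta, n) \neq (0,0)}
  \frac{Q^{\beta} e^{t_{2} \cdot \beta}}{n!}
  \Big\langle \frac{e^{-t_{2}/z} a}{-z-\psi}, \, b, \, t', \ldots, t' \Big\rangle_{n+2, \beta}.
\end{equation}
Up to the sign of $z$, the spaces $\bT^{X}_{t} = L_{X}^{-1} H^{*}(X)[[z]]$ are the tangent
spaces of Givental's Lagrangian cone, and the cone is the union of the $z \bT^{X}_{t}$. So they
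encode all genus-0 descendant invariants. The {\it crepant transformation conjecture}, in the
form due to Coates-Iritani-Tseng \cite{CIT} and Coates-Ruan \cite{CR}, reads as follows for
smooth varieties.

\vspace{6pt}
\noindent {\bf Conjecture B}: {\it If $X$ and $X'$ are crepant resolutions of $S$, then a
degree-preserving symplectic transformation, independent of $t$ and $Q$, identifies their
Lagrangian cones after analytic continuation.}

\begin{thm} \label{thm:B}
Let $X$ and $X'$ be birational over $S$, and let $K_{X}$ and $K_{X'}$ be nef over $S$. Then
$L_{X}$ continues analytically along a chain of charts from $\cE_{X}$ to $\cE_{X'}$, and its
continuation equals $L_{X'} \bU$. Here
\[ \bU: H^{*}(X)[z, z^{-1}] \longrightarrow H^{*}(X')[z, z^{-1}] \]
is a $\C[z, z^{-1}]$-linear isomorphism, independent of $t$ and $Q$, with the following
properties.

(a) $\bU$ preserves degrees, where $\deg z = 2$, and $(\bU(-z) a, \, \bU(z) b) = (a, b)$.

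(b) $\bU$ commutes with multiplication by $c_{1}$ and by each $\ell_{a}$.

(c) If $X \to S$ is birational, then $\bU 1 = 1 + O(z^{-1})$.

\noindent In particular $\bU$ maps the continuation of the family $\bT^{X}$ to the family
$\bT^{X'}$, and Conjecture B holds.
\end{thm}
As in \cite{LLW}, the continuation is taken order by order in $Q$; the precise meaning is given
before Lemma~\ref{lem:continue}. The theorem covers every flop between smooth projective varieties
over a projective base, and every pair of birational smooth minimal models.

Suppose now that $c_{1}(X) = 0$ and that $S$ is a point. The small quantum connection is then the
A-model variation of Hodge structure. Its period map sends $t \in D_{X} \cap H^{2}(X)$ to the flag
\[ F_{p}(t) = L_{X}(t, 1)^{-1} \big( H^{0} \oplus H^{2} \oplus \cdots \oplus H^{2p} \big) \]
in $H^{ev}(X)$. The next statement goes back to Morrison \cite{Mo}.

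\vspace{6pt}
\noindent {\bf Conjecture C}: {\it The A-model variations of Hodge structure of birational
Calabi-Yau manifolds are analytic continuations of each other.}
\vspace{6pt}

\noindent The closest general result that we know is McLean's theorem \cite{Mc}. It identifies
the small quantum algebras after a change of Novikov rings, and does not compare the connections.
We call two submanifolds of a complex manifold analytic continuations of each other if they are
joined by a finite chain of connected locally closed submanifolds, in which consecutive members
share a nonempty open subset.

\begin{thm} \label{thm:C}
Let $X$ and $X'$ be birational smooth projective varieties with $c_{1}=0$. Then the linear map
$\bU|_{z=1}$ carries an analytic continuation of a germ of the period image of $X$ onto a germ of
the period image of $X'$. Thus Conjecture C holds in every dimension.
\end{thm}

These results have limits. They concern genus 0 and smooth varieties. The path of continuation is
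not explicit, and we do not show that $\bU$ comes from an algebraic correspondence or a
Fourier-Mukai functor, as refined versions of the conjectures predict. Theorem~\ref{thm:A}
allows a nonlinear change of parameters, and it says nothing about Stokes data at $z=0$.

One step in our proof of Theorem~\ref{thm:B} resembles the method by which X. Liu \cite{L} obtained vanishing
identities. He transforms descendants by the genus-0 two-point functions, observes that
alternating pairings are unchanged, and then removes the unwanted terms by counting dimensions.
Here the transformation is $L_{X}$. A dimension count bounds its poles in $z$, and the invariance
of the pairing gives the same bound for its inverse. This allows us to carry it through charts
which do not come from any variety.

The chain of charts is built from the decomposition theorems of Iritani \cite{I3} and
Iritani-Koto \cite{IK}. We use a complex analytic version of the atoms of Katzarkov, Kontsevich,
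Pantev and Yu \cite{KKPY}, who work over a non-archimedean field and recover the equality of Hodge
numbers of birational Calabi-Yau manifolds. We count atoms with the weights of Batyrev's stringy
Euler number \cite{Ba}, and we check invariance by weak factorization, as Borisov and Libgober
\cite{BL} did for elliptic genera.

Section~\ref{sec:conv} establishes the convergence of \eqref{eqn:product}.
Section~\ref{sec:blowup} turns the formal decomposition theorems into analytic ones. The three
theorems above are deduced in Section~\ref{sec:proof}.

\section{Convergence of the quantum product}
\label{sec:conv}

In this section $C$ is a positive constant which may change from line to line, and which never
depends on $n$ or $d$.

\begin{thm} \label{thm:conv}
Let $Y$ be a smooth projective variety, $h$ an ample class, and $\{\gamma_{\alpha}\}$ a
homogeneous basis of $H^{*}(Y)$. For all $d \geq 1$, $n \geq 0$ and
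$\alpha_{1}, \ldots, \alpha_{n}$,
\[ \sum_{h \cdot \beta = d}
  \big| \langle \gamma_{\alpha_{1}}, \ldots, \gamma_{\alpha_{n}} \rangle_{n, \beta} \big|
  \leq C^{n+d} d^{n}. \]
\end{thm}
Convergence for special targets is proved in \cite{I1, Z, LLYZ, I4}. The introduction of
\cite{I4} also reports a general bound of McLean, which to our knowledge is not exponential in
$d$. We will express the virtual class by Segre classes, following Siebert \cite{Si}, and compare
it with an integral over stable maps to a homogeneous space.

Any two ample classes are comparable on effective curves, so it is enough to treat one $h$.
Choose an embedding $Y \subsetneq \mathbb{P}(V)$. Together with the Gauss map it embeds $Y$ in
\[ G = \mathbb{P}(V) \times {\rm Gr}(\dim Y + 1, V). \]
Let $A = \cO(1,1)$ and $h = c_{1}(A)$. The normal bundle of $Y$ in $\mathbb{P}(V)$ is the
restriction of $\cO(1) \boxtimes {\cal Q}$, where ${\cal Q}$ is the universal quotient bundle.
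Hence the class of $N = N_{Y/G}$ in K-theory is the restriction of a homogeneous bundle $N'$ on $G$.

Fix a curve class $\delta$ on $G$ of degree $d \geq 1$. Let $\Mb = \Mb_{0,n}(G, \delta)$, a smooth
irreducible stack, with universal curve $\pi$ and universal map $f$. Call a homogeneous bundle $W$
on $G$ {\it positive} if it is a quotient of a direct sum of positive powers of $A$ by a
subbundle $K$ such that $K \otimes A^{-1}$ is globally generated. Every homogeneous bundle becomes
positive after twisting by any sufficiently high power of $A$. For positive $W$ set
\[ \cF(W) = \pi_{*}(\omega_{\pi} \otimes f^{*}W) = (R^{1}\pi_{*} f^{*}W^{\vee})^{\vee}. \]
The bundle $f^{*}A^{-1}$ has no sections on any fiber of $\pi$, so neither do $f^{*}W^{\vee}$ and
$f^{*}K^{\vee}$. Therefore $\cF(W)$ is a vector bundle of rank at most $Cd$, and it is a quotient
of a sum of bundles $\cF(A^{j})$ with $j \geq 1$.

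\begin{lem} \label{lem:gg}
For positive $W$, there is a projective variety $B$ with a generically finite surjection
$B \to \Mb$ such that the pullback of $\cF(W)$ is globally generated.
\end{lem}
{\bf Proof}: Finitely many such covers are dominated by a single one, so we may take $W = A^{j}$.
Put $e = jd$. For $g \in H^{0}(G, A^{j})$, let $O_{g} \subset \Mb$ be the open set where $f^{*}g$
vanishes exactly at $e$ distinct smooth unmarked points. Finitely many of the $O_{g}$ cover $\Mb$.
Ordering the zeros gives a finite \'etale cover of $O_{g}$ inside $\Mb_{0,n+e}(G, \delta)$. Let
$B_{g}$ be its closure, with new markings $x_{1}, \ldots, x_{e}$.

Let $\omega_{ab}$ be the section of $\omega_{\pi}(x_{a}+x_{b})$ with residues $1$ and $-1$. Since
$f^{*}g$ vanishes along every $x_{a}$, the products $f^{*}g \cdot \omega_{ab}$ are sections of
$\cF(A^{j})$ on all of $B_{g}$. They generate it over $O_{g}$, because the $\omega_{ab}$ span the
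sections of $\omega(\sum x_{a})$ on a curve of genus 0. Any $B$ dominating the finitely many
$B_{g}$ has the required property.
$\Box$

\begin{lem} \label{lem:mass}
Let $h_{i}$ be the pullback of $h$ from the $i$-th factor of $Y^{n}$, and let
$\Pi = \prod_{i} (1-h_{i})^{-1}$. For every effective cycle $Z$ on $Y^{n}$,
\[ \Big| \int_{Z} \gamma_{\alpha_{1}} \times \cdots \times \gamma_{\alpha_{n}} \Big|
   \leq C^{n} \int_{Z} \Pi. \]
\end{lem}
{\bf Proof}: Represent $h$ by a K\"ahler form. By a partition of unity, each $\gamma_{\alpha}$ is
represented by a finite sum of forms $\chi \, \eta \wedge \overline{\zeta}$. Here $\chi$ is a
bounded function, and $\eta$, $\zeta$ are wedge products of $(1,0)$-forms $\theta$ with
$\sqrt{-1} \, \theta \wedge \overline{\theta} \leq h$. The integrand is then a sum of at most
$C^{n}$ forms of the same shape on $Y^{n}$, with $|\chi| \leq C^{n}$.

On a component of $Z$ of dimension $k$, only the terms with $\eta$ and $\zeta$ of degree $k$
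contribute. For these,
$2 |\eta \wedge \overline{\zeta}| \leq |\eta \wedge \overline{\eta}| +
|\zeta \wedge \overline{\zeta}|$ as volume forms. Each term on the right is at most a monomial
$\prod h_{i}^{p_{i}}$, whose integral is at most $\int_{Z} \Pi$.
$\Box$

Write $\sigma(\cF) = c(\cF^{\vee})^{-1}$. If $\cF$ is globally generated, then $c_{i}(\cF)$ and
$\sigma_{i}(\cF)$ take effective classes to effective classes \cite[Chapter 12]{F}.

\begin{lem} \label{lem:loc}
For fixed positive bundles $W$ and $W'$,
\[ \Big| \int_{\Mb} c(\cF(W)) \, \sigma(\cF(W')) \prod_{i=1}^{n} (1 - {\rm ev}_{i}^{*}h)^{-1} \Big|
   \leq C^{n+d} d^{n}. \]
\end{lem}
{\bf Proof}: We localize with respect to a maximal torus of $GL(V) \times GL(V)$. Specialize the
equivariant parameters to complex numbers so that the roots are nonzero and no two
non-proportional roots have real ratio. Then every segment joining roots $\alpha$ and
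$\alpha' \neq -\alpha$ stays away from 0.

The fixed loci are indexed by trees $\Gamma$. A vertex $v$ is labelled by a fixed point of $G$,
and has $k_{v}$ edges and $n_{v}$ markings. An edge $e$ is a cover of degree $d_{e}$ of an
invariant line, and $\sum d_{e} = d$. On a fixed locus, the Chern roots of $\cF(W)$ and $\cF(W')$
and the classes ${\rm ev}_{i}^{*}h$ are constants. They lie in the convex hull of the weights of
$W$, $W'$ and $A$, so they are uniformly bounded. The part of the integrand of degree $\dim \Mb$
therefore restricts to the coefficient of $x^{\dim \Mb}$ in a product of at most $C(n+d)$ factors
$(1 + wx)^{\pm 1}$ with $|w| \leq C$. As $\dim \Mb \leq C(n+d)$, Cauchy's inequality bounds this
coefficient by $C^{n+d}$.

It remains to bound $\sum_{\Gamma} |I_{\Gamma}|$, where $I_{\Gamma}$ is the integral of the
inverse Euler class of the normal bundle. By \cite{K, GP},
\[ I_{\Gamma} = \frac{1}{|{\rm Aut}\, \Gamma|} \prod_{e} \frac{1}{d_{e} \epsilon_{e}}
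  \prod_{v} \bigg\{ e(T_{v}G)^{k_{v}-1} \prod_{e \ni v} \frac{d_{e}}{\alpha_{v,e}} \cdot
  \Big( \sum_{e \ni v} \frac{d_{e}}{\alpha_{v,e}} \Big)^{k_{v}+n_{v}-3} \bigg\}. \]
Here $\alpha_{v,e}$ is the tangent weight of the line at $v$, and $\epsilon_{e}$ is the product of
the nonzero weights on the sections of $f^{*}TG$ over the edge.

The tangent bundle of the line contributes $\pm (d_{e}!)^{2} (\alpha_{v,e}/d_{e})^{2d_{e}}$ to
$\epsilon_{e}$. The other weights number at most $Cd_{e}$ and lie on the segments considered
above. Hence $|\epsilon_{e}|^{-1} \leq C^{d_{e}}$. Put $d_{v} = \sum_{e \ni v} d_{e}$. The sum at
$v$ has modulus at most $Cd_{v}$. If its exponent is negative, then $k_{v} \leq 2$, and its
modulus is at least $C^{-1}$ because two tangent weights at one fixed point are never opposite.
Thus
\[ |I_{\Gamma}| \leq \frac{C^{n+d}}{|{\rm Aut}\, \Gamma|} \prod_{v} d_{v}^{\, k_{v}+n_{v}}. \]
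Summing $\prod d_{v}^{n_{v}}$ over the positions of the markings gives $(2d)^{n}$. Also
$d_{v}^{k_{v}} \leq (k_{v}-1)! \, 2^{k_{v}} e^{d_{v}}$. Finally, the sum of
$\prod_{v} (k_{v}-1)!/|{\rm Aut}\, \Gamma|$ over unmarked $\Gamma$ is at most the number of plane
trees with at most $d$ edges, decorated with fixed points and with edge degrees of sum $d$. This
number is at most $C^{d}$.
$\Box$

\vspace{10pt}
\noindent
{\bf Proof of Theorem \ref{thm:conv}}:

Let ${\cal M} \subset \Mb$ be the closed substack of maps which factor through $Y$. It is the
disjoint union of the $\Mb_{0,n}(Y, \beta)$ with $\beta$ mapping to $\delta$. We first realize it
as a zero scheme.

Choose $j \geq 1$ so that the ideal of $Y$ is generated by sections $g_{a}$ of $A^{j}$, and let
$y_{b}$ be a basis of $H^{0}(G, A^{j})$. The twisted 1-forms $g_{a} dy_{b} - y_{b} dg_{a}$ pull
back to a section of $\cF_{0} = \cF(W_{0})$, where $W_{0}$ is a sum of copies of $A^{2j}$. This
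section vanishes on ${\cal M}$. Conversely, suppose that it vanishes for a stable map over an
Artin local ring. Then
\[ f^{*}g_{a} \cdot f^{*}(y_{b} dy_{c} - y_{c} dy_{b}) = 0, \]
so $f^{*}g_{a}$ vanishes on the open set where $f$ is an immersion. This set meets every
noncontracted component. A section of $f^{*}A^{j}$ which vanishes there is zero: over a field this
follows from connectedness, and in general it follows from flatness by induction on the length.
So the zero scheme is exactly ${\cal M}$.

Since $N$ is globally generated, $\pi_{*}f^{*}N$ is a vector bundle on ${\cal M}$. It is the
obstruction bundle of ${\cal M}$ relative to $\Mb$. Hence $[{\cal M}]^{vir}$ is the part of
expected dimension of
\[ c(\pi_{*}f^{*}N) \cap s({\cal M}, \Mb) \]
(see \cite{Si, Ma}). The element $1-[A^{i}]$ is nilpotent in $K(G)$ for every $i$, so we can write
$[N'^{\vee}] = [W_{1}] - [W_{2}]$ with $W_{1}$ and $W_{2}$ positive. Put $\cF_{i} = \cF(W_{i})$.
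Serre duality gives $[\pi_{*}f^{*}N] = [\cF_{2}^{\vee}] - [\cF_{1}^{\vee}]$. The bundles $W_{0}$,
$W_{1}$, $W_{2}$ do not depend on $n$ or $\delta$.

Apply Lemma~\ref{lem:gg} to their sum to get $\rho: B \to \Mb$. After a blowup we may assume that
$\Delta = \rho^{-1}({\cal M})$ is a Cartier divisor. Then ${\cal R} = \cF_{0}/\cO(\Delta)$ is a
globally generated bundle on $B$, and $c(\cF_{0}) = (1+\Delta) \, c({\cal R})$. By the
functoriality of Segre classes \cite[Proposition 4.2]{F}, the class
$\deg \rho \cdot [{\cal M}]^{vir}$ is the pushforward of one graded part of
\[ c(\cF_{2}^{\vee}) \, c(\cF_{1}^{\vee})^{-1} c(\cF_{0})^{-1} c({\cal R}) \cap [\Delta]. \]
This is a sum, with signs, of the effective classes
$c_{i}(\cF_{2}) \sigma_{j}(\cF_{1}) \sigma_{k}(\cF_{0}) c_{l}({\cal R}) \cap [\Delta]$. Apply
Lemma~\ref{lem:mass} to each of them, separately for each $\beta$. We obtain
\[ \deg \rho \sum_{\beta \mapsto \delta}
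  \big| \langle \gamma_{\alpha_{1}}, \ldots, \gamma_{\alpha_{n}} \rangle_{n, \beta} \big|
  \leq C^{n} \int_{B} \Pi \, c(\cF_{2}) \sigma(\cF_{1}) \sigma(\cF_{0})
   \big( c(\cF_{0}) - c({\cal R}) \big). \]
The term which is subtracted is nonnegative, so we may drop it. What is left is pulled back from
$\Mb$. The factor $\deg \rho$ cancels, and Lemma~\ref{lem:loc} applies. There are only $d+1$
classes $\delta$ of degree $d$, so the theorem follows.
$\Box$

\vspace{6pt}
Let $|t'|$ be the sum of the moduli of the coordinates of $t'$. By Theorem~\ref{thm:conv}, the
part of degree $d$ of \eqref{eqn:product} is at most
$C^{d} e^{Cd|t'|} \max_{\beta} |e^{t_{2} \cdot \beta}|$. So for large $c$ the product is
holomorphic on the convex open set
\[ D_{Y} = \big\{ \, t \mid {\rm Re}(t_{2} \cdot \beta) < -c \, (1+|t'|) \, h \cdot \beta
   \mbox{ for all } \beta \in \overline{NE}(Y) \setminus 0 \, \big\}. \]
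Note that if $t$ stays in any bounded set and $h'$ is ample, then $t + h' \log x \in D_{Y}$ for all
small $x > 0$. In particular, different choices of $c$ and $h$ give adjacent charts.

\section{Blowups and projective bundles}
\label{sec:blowup}

The {\it product} $\cE_{1} \boxplus \cE_{2}$ of two charts is the direct sum of their pullbacks to
$M_{1} \times_{\C^{s}} M_{2}$. The following splitting is a variant of those in
\cite{HM, HYZZ, KKPY}. We prove it because our charts have the extra parameters $Q$.

\begin{lem} \label{lem:split}
The germ of a chart at $p \in D$ is canonically a product of germs of charts, one for each
eigenvalue of $\cU(p)$.
\end{lem}
{\bf Proof}: Near $p$ the spectrum of $\cU$ consists of disjoint clusters, which split $\cE/z\cE$
into blocks. The operator ${\rm ad}\, \cU$ is invertible on the off-diagonal blocks. We can
therefore lift the splitting, order by order in $z$ on one fixed neighborhood, to a
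$\nabla_{\partial_{z}}$-invariant splitting $\cE = \bigoplus \cE_{i}$. For $i \neq j$, a linear
map $\cE_{i} \to \cE_{j}[z^{-1}]$ commuting with $\nabla_{\partial_{z}}$ is zero, since its
leading coefficient intertwines operators with disjoint spectra. It follows that the splitting is
unique, that it is preserved by every $\nabla_{\xi}$, and that it is orthogonal.

The projectors onto $\cE_{i}/z\cE_{i}$ are polynomials in $\cU$. By (ii) they split the algebra
$T_{M/\C^{s}}$ into ideals $T_{i}$. The sum of the $T_{j}$ with $j \neq i$ consists of the
vertical vector fields $\xi$ for which $\nabla_{\xi}$ has no pole on $\cE_{i}$. It is involutive
by flatness. Let $M \to M_{i}$ be its local space of leaves. Taking horizontal sections along the
leaves descends $\cE_{i}$, with its connection and pairing, to a chart on $M_{i}$ with algebra
$T_{i}$. The map from $M$ to the fiber product of the $M_{i}$ has invertible differential.
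$\Box$

Call a chart an {\it atom} if $\cU$ has exactly one eigenvalue at each point of $D$. Let
${\cal A}$ be the free abelian group on the classes of atoms under analytic continuation. Call
$p \in D$ {\it general} if the number of eigenvalues of $\cU(p)$ is maximal. The factors at a
general point are germs of atoms, and we let $\ba(\cE) \in {\cal A}$ be the sum of their classes.
By Lemma~\ref{lem:split} this sum is locally constant in $p$. The general points form a connected
dense open subset of $D$. So $\ba(\cE)$ is well defined, and it is the same for adjacent charts.

\begin{lem} \label{lem:atoms}
(a) $\ba(\cE_{1} \boxplus \cE_{2}) = \ba(\cE_{1}) + \ba(\cE_{2})$.

(b) If $\ba(\cE) = \ba(\cE')$, then $\cE$ and $\cE'$ are analytic continuations of each other.
\end{lem}
{\bf Proof}: Flatness gives $\xi({\rm tr}\, \cU) = {\rm tr}\, C_{\xi}$ on each factor. Hence the
vector field with $C_{\xi} = {\rm id}$ moves every eigenvalue with unit speed. We can therefore
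find a general point of the product at which the spectra of $\cE_{1}$ and $\cE_{2}$ are disjoint,
and (a) follows. For (b), match the factors of $\cE$ and $\cE'$ at general points and join each
pair by a chain. Make the lengths equal by repeating charts, and take the product of the chains.
$\Box$

The next lemma will give the convergence of the decomposition isomorphisms. Estimates of a similar
kind appear in \cite{I1, CI}.

\begin{lem} \label{lem:major}
Let $y = (y_{1}, \ldots, y_{l})$ and $\theta = \sum y_{i} \partial_{y_{i}}$. Let $A(y)$ be a
convergent matrix series with $A(0)$ nilpotent, and let $B(y)$ be a formal one. Suppose that an
invertible formal series $\Psi = \sum_{k \geq 0} \Psi_{k}(y) z^{k}$ satisfies
\[ z \, \theta \Psi = \Psi A - B \Psi, \qquad |\Psi_{k}(0)| \leq C^{k+1} k!. \]
Then $B$ and all the $\Psi_{k}$ converge on a common neighborhood of $y=0$.
\end{lem}
{\bf Proof}: After a constant change of basis we have $\Psi_{0}(0) = 1$. Put $R = \Psi|_{y=0}$ and
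$N = A(0)$. The equation at $y=0$ shows that $B(0) = N$ and that $R$ commutes with $N$. Let
$\Phi = \Psi R^{-1}$ and $\tilde{A} = RAR^{-1}$, and denote the part of degree $d$ in $y$ by a
superscript $(d)$. Then $\Phi^{(0)} = 1$, and for $d \geq 1$,
\[ zd \, \Phi^{(d)} + [N, \Phi^{(d)}] + B^{(d)} = \Theta^{(d)}
  := \tilde{A}^{(d)} + \sum_{0<i<d} \big( \Phi^{(d-i)} \tilde{A}^{(i)} - B^{(i)} \Phi^{(d-i)} \big). \]
Choose $\nu \geq 1$ with $({\rm ad}\, N)^{\nu} = 0$. Comparing powers of $z$ gives
\begin{equation} \label{eqn:solve}
 \Phi^{(d)}_{k} = \sum_{j=1}^{\nu} d^{-j} (-{\rm ad}\, N)^{j-1} \Theta^{(d)}_{k+j}, \qquad
 B^{(d)} = \Theta^{(d)}_{0} - [N, \Phi^{(d)}_{0}].
\end{equation}

Let $|\cdot|$ be the supremum of the operator norm over the unit polydisc in $y$, and set
\[ \Big\| \sum_{k} F_{k} z^{k} \Big\|_{d} = \sum_{k} \frac{|F_{k}| \, r^{k}}{w(d,k)}, \qquad
   w(d,k) = \frac{(\nu d + k)!}{(\nu d)!}. \]
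These norms are submultiplicative, and they decrease as $d$ grows. Fix $r>0$ so small that
$\|R-1\|_{0} < 1$. Then $a_{d} = \|\tilde{A}^{(d)}\|_{0}$ grows at most exponentially. For
$1 \leq j \leq \nu$ we have
\[ w(d-1, k+j) \leq (\nu d)^{j} \, w(d,k). \]
So \eqref{eqn:solve} bounds $b_{d} = \|\Phi^{(d)}\|_{d} + |B^{(d)}|$ by
$K \|\Theta^{(d)}\|_{d-1}$, with $K$ independent of $d$. Consequently
\[ b_{d} \leq K \Big( a_{d} + \sum_{0<i<d} b_{d-i} (a_{i} + b_{i}) \Big). \]
Put $a(x) = \sum_{d \geq 1} a_{d} x^{d}$. The series $\sum_{d \geq 1} b_{d} x^{d}$ is majorized by
the solution of $b = K(a + ab + b^{2})$ with $b(0)=0$, which is analytic by the implicit function
theorem. Hence $b_{d} \leq C_{1}^{d}$ for some $C_{1}$, and
$|\Phi^{(d)}_{k}| \leq C_{1}^{d} r^{-k} (\nu d + k)^{k}$. The resulting radius of convergence in
$y$ does not depend on $k$.
$\Box$

We now recall the decomposition theorems. Let $Y$ be smooth and projective, let $r \geq 2$, and
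let $\varphi: \tilde{Y} \to Y$ be one of the following.
\begin{itemize}
\item The blowup along a smooth connected $Z$ of codimension $r$. Put
$(Y_{1}, \ldots, Y_{r}) = (Y, Z, \ldots, Z)$, let $-p$ be the class of the exceptional divisor,
and let $p_{1} = 0$ and $p_{j} = -c_{1}(N_{Z/Y})/(r-1)$ for $j>1$.
\item The bundle of lines in a vector bundle $V$ of rank $r$, twisted so that $V^{\vee}$ is
globally generated. Put $Y_{j} = Y$, $p = c_{1}(\cO(1))$ and $p_{j} = -c_{1}(V)/r$.
\end{itemize}
Let $\mathfrak{Q}$ be the Novikov variable of $Y$ and let $q$ be one more variable. In
\eqref{eqn:product}, replace $Q^{\beta}$ by $\mathfrak{Q}^{\bar{\beta}} q^{p \cdot \beta}$ for
$\tilde{Y}$, and by $\mathfrak{Q}^{\bar{\beta}} q^{p_{j} \cdot \beta}$ for $Y_{j}$. Here
$\bar{\beta}$ is the image of $\beta$ in $Y$.

\begin{thm}[Iritani \cite{I3}, Iritani-Koto \cite{IK}] \label{thm:Iritani}
There are formal maps $f_{j}(\tau) \in H^{ev}(Y_{j})$ of $\tau \in H^{ev}(\tilde{Y})$, and an
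isomorphism $\Psi$ from the quantum connection of $\tilde{Y}$ to the direct sum of the pullbacks
by $f_{j}$ of those of the $Y_{j}$, with the following properties.

(a) The $f_{j}$ are power series in $\mathfrak{Q}$ and $\tau$, and $\Psi$ is a power series in
$\mathfrak{Q}$, $\tau$ and $z$. By homogeneity, each coefficient of each entry is a constant times
a rational power of $q$.

(b) $\Psi$ preserves parity and the pairing. It commutes with the connection in the directions of
$\tau$, of $z$ and of the Novikov variables.

(c) $\Psi$ and the Jacobian of $f = (f_{1}, \ldots, f_{r})$ are invertible at
$\mathfrak{Q} = \tau = z = 0$.
\end{thm}

For a smooth projective variety $Y$ over $S$, write $\ba(Y) = \ba(\cE_{Y})$. We extend this
additively to disjoint unions.

\begin{pro} \label{pro:blowup}
In both cases, $\ba(\tilde{Y}) = \ba(Y_{1}) + \cdots + \ba(Y_{r})$.
\end{pro}
{\bf Proof}: Choose an ample divisor class $h$ on $Y$ such that $h+p$ is ample on $\tilde{Y}$.
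Substitute $\mathfrak{Q}^{\beta} = x^{h \cdot \beta} Q^{\beta}$, and give $q$ a small positive
value. By part (a) of Theorem~\ref{thm:Iritani}, $f$ and the $z$-coefficients of $\Psi$ become
formal power series in $y = (x, Q, \tau)$. The weight of a curve class on $\tilde{Y}$ is
\[ (x/q)^{h \cdot \beta} \, q^{(h+p) \cdot \beta} \, Q^{\beta}, \]
so its quantum product is holomorphic near $y=0$ by Theorem~\ref{thm:conv}.

Let $\ell = \sum \ell_{a}$. The compatibility of $\Psi$ with $\nabla_{\theta}$ is the equation of
Lemma~\ref{lem:major}, with
\[ A = (h + \ell + \tau) \star, \qquad B = \bigoplus_{j} \, (h + \ell + \theta f_{j}) \star. \]
At $y=0$ only curves contracted by $\varphi$ contribute. By the divisor equation, $A(0)$ is then
the cup product with $h + \ell$, which is nilpotent.

Next we bound $\Psi|_{y=0}$. At $y=0$ the product of $Y_{j}$ is the cup product, and its Euler
field is a scalar $u_{j}$ plus classes of degree at least 2. Conjugation by $z^{\mu}$ shows that
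its connection in $z$ is regular singular up to a twist by $e^{u_{j}/z}$. The connection of
$\tilde{Y}$ at $y=0$ is formally isomorphic to the sum of these. So $\Psi|_{y=0}$ solves a linear
differential system with rational coefficients whose slopes at $z=0$ belong to $\{0, 1\}$. By
Ramis's theorem \cite{Ra}, every formal power series solution of such a system has $k$-th
coefficient at most $C^{k+1} k!$.

Lemma~\ref{lem:major} now shows that $B$ and all the $\Psi_{k}$ converge on one polydisc. Applying
$B$ to the units of the $H^{*}(Y_{j})$, we see that $\theta f$ converges, and hence so does $f$.
The product of $Y_{j}$ is holomorphic near $x = Q = 0$ and the parameter $f_{j}(0)$, by the remark
at the end of Section~\ref{sec:conv}. So the formal identities of Theorem~\ref{thm:Iritani} are
identities of holomorphic functions, order by order in $z$.

Fix a small $x>0$. For $(\tau, Q)$ near zero, consider the points
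\[ \tau + h \log x + p \log q \in D_{\tilde{Y}}, \qquad
   f_{j} + h \log x + p_{j} \log q \in D_{Y_{j}}. \]
By part (c), sending the first to the collection of the others is a local biholomorphism over
$\C^{s}$. Together with $\Psi$ it makes $\cE_{\tilde{Y}}$ adjacent to
$\cE_{Y_{1}} \boxplus \cdots \boxplus \cE_{Y_{r}}$. Now apply Lemma~\ref{lem:atoms}(a).
$\Box$

\section{Proof of the main results}
\label{sec:proof}

We begin with the operator $L_{X}$. It is standard (see \cite{I2}) that $L_{X}$ is holomorphic
for $t \in D_{X}$ and $z \neq 0$ once the quantum product converges, and that it transforms the
quantum connection into the classical one:
\[ L_{X}^{-1} \circ \nabla \circ L_{X} = \nabla^{X}
   := d + \sum_{a} \frac{\ell_{a}}{z} \frac{dQ_{a}}{Q_{a}}
      + \Big( \mu - \frac{c_{1}(X)}{z} \Big) \frac{dz}{z}. \]
It also satisfies
\begin{equation} \label{eqn:unitary}
 (L_{X}(-z) a, \, L_{X}(z) b) = (a, b).
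\end{equation}
The coefficients of \eqref{eqn:unitary} are the alternating identities of \cite[Lemma 2.1]{L}. We
combine them with the following dimension count.

\begin{lem} \label{lem:dim}
Suppose that $K_{X}$ is nef over $S$. Then $\cE_{X}$ is an atom with eigenvalue $t_{0}$. Moreover
$e^{t_{0}/z} L_{X}$ and its inverse are power series in $Q$ whose coefficients are polynomials in
$z^{-1}$.
\end{lem}
{\bf Proof}: By the string equation, $t_{0}$ does not affect the product, and it enters $L_{X}$
only through the factor $e^{-t_{0}/z}$. So we may assume that $t' \in H^{\geq 4}(X)$. At $Q=0$
only classes with $c_{1} \cdot \beta \leq 0$ occur. The dimension constraint then shows that
$(E - t_{0}) \star$ strictly raises degrees, which gives the first claim.

By the cone theorem, $K_{X} + (m+1) \ell$ is nef, where $\ell = \sum \ell_{a}$. An invariant in
\eqref{eqn:L} containing $\psi^{k}$ vanishes unless $k + 2n \leq m - 1 + n + c_{1} \cdot \beta$.
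This forces $k \leq m - 1 + (m+1) \, \ell \cdot \beta$, so $k$ is bounded for each monomial in
$Q$. The claim for the inverse follows from \eqref{eqn:unitary}.
$\Box$

Let $\cE$ be an atom, with eigenvalue $u: D \to \C$. Near a point of $D$, choose a product
decomposition of $M$ over $\C^{s}$ and a frame of $\cE$. An {\it $X$-calibration} is an expression
\[ \Sigma = e^{-u/z} \sum_{k \in \mathbb{N}^{s}} \Sigma_{k} Q^{k} \]
which maps $H^{*}(X)$ isomorphically to $\cE[z^{-1}]$, preserves parity and the pairing, and
satisfies $\nabla \circ \Sigma = \Sigma \circ \nabla^{X}$. The $\Sigma_{k}$ are required to be
matrices over $\cO_{D}[[z]][z^{-1}]$. This notion does not depend on the choices, and it is
preserved by isomorphisms of germs. To continue $\Sigma$ means to continue the coefficient of every
$Q^{k} z^{j}$ as a holomorphic function. Lemma~\ref{lem:dim} says that $L_{X}$ is an
$X$-calibration of $\cE_{X}$.

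\begin{lem} \label{lem:continue}
An $X$-calibration of an atom near $p \in D$ continues, as an $X$-calibration, along every path in
$D$ starting at $p$.
\end{lem}
{\bf Proof}: Let $\cE_{D}$ be the restriction of $\cE$ to $D$, and put
$\nabla' = e^{u/z} \circ \nabla \circ e^{-u/z}$. Let $\Lambda \subset \cE_{D}[z^{-1}]$ be the
smallest $\cO_{D}[[z]]$-submodule which contains $\cE_{D}$ and is stable under $\nabla'_{\xi}$ for
all vector fields $\xi$ on $D$.

Near $p$ the columns of $\Sigma_{0}$ form a horizontal frame, and both $\Sigma_{0}$ and its
inverse have poles of finite order. Hence $\Lambda \subset z^{-N} \cE_{D}$ near $p$ for some $N$.
This inclusion says that certain Laurent coefficients of the iterated covariant derivatives of a
frame are zero. By the identity theorem it holds on all of $D$.

It follows that each $z^{-i} \Lambda / z^{j} \Lambda$ is a coherent $\cO_{D}$-module. It has a flat
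connection, so it is a flat vector bundle. Therefore the columns of $\Sigma_{0}$ continue along
every path, with poles of bounded order. They still preserve the pairing, so $\Sigma_{0}$ stays
invertible.

Now work on a coordinate polydisc, and let $\vartheta = \sum Q_{a} \partial_{Q_{a}}$. In the frame
$\Sigma_{0}$ we have $\nabla_{\vartheta} = \vartheta + \ell/z + O(Q)$. The operator
$k + z^{-1} {\rm ad}\, \ell$ is invertible for $k \geq 1$. So there is a unique gauge transformation
$\Gamma = 1 + O(Q)$ on the polydisc which removes the term $O(Q)$. Wherever $\Sigma$ is already
defined, it equals $e^{-u/z} \Sigma_{0} \Gamma$. This formula extends $\Sigma$ to the polydisc, and
its defining identities persist by the identity theorem. Finitely many polydiscs cover the path.
$\Box$

\vspace{10pt}
\noindent
{\bf Proof of Theorem \ref{thm:A}}:

By Lemma~\ref{lem:atoms}(b), it suffices to prove that $\ba(X) = \ba(X')$. Since ${\cal A}$ is
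free, we may work in ${\cal A} \otimes \mathbb{Q}$.

By Bittner's theorem \cite[Section 5]{Bi}, the Grothendieck group of varieties over $S$ is
generated by the smooth projective ones, subject only to $[\emptyset] = 0$ and the relations
\[ [{\rm Bl}_{Z} Y] - [\mathbb{P}(N_{Z/Y})] = [Y] - [Z]. \]
Proposition~\ref{pro:blowup} shows that $\ba$ respects these relations, so it extends additively
to all varieties over $S$. It also gives $\ba(Y \times \mathbb{P}^{1}) = 2 \, \ba(Y)$ on the
generators. Therefore
\begin{equation} \label{eqn:torus}
 \ba(T \times \C^{*}) = 0
\end{equation}
for every variety $T$ over $S$.

Let $Y$ be smooth and projective over $S$, with a simple normal crossing divisor
$\Delta = \sum (w_{i}-1) \Delta_{i}$, where all $w_{i} \geq 1$. Let $\Delta_{I}^{\circ}$ be the
set of points which lie on $\Delta_{i}$ exactly for $i \in I$, and define
\[ \ba(Y, \Delta) = \sum_{I} \ba(\Delta_{I}^{\circ}) \prod_{i \in I} w_{i}^{-1}. \]
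Components with $w_{i} = 1$ can be added or omitted freely.

Let $\varphi: \tilde{Y} \to Y$ be the blowup of a smooth center $Z$ of codimension $r$ which has
normal crossings with the $\Delta_{i}$. We claim that
\begin{equation} \label{eqn:stringy}
 \ba(\tilde{Y}, \, \varphi^{*}\Delta + K_{\tilde{Y}/Y}) = \ba(Y, \Delta).
\end{equation}
List the weights of the components containing $Z$, and add weights equal to 1 to obtain $r$
numbers $w_{1}, \ldots, w_{r}$. The exceptional divisor has weight $w_{1} + \cdots + w_{r}$.
Stratify $Z$ so that, over each stratum, the remaining components either contain the stratum or
miss it, and the exceptional divisor is a trivial $\mathbb{P}^{r-1}$-bundle. We can arrange that
the strict transforms of the listed components cut out coordinate hyperplanes in it. By
\eqref{eqn:torus}, only the $r$ coordinate points of $\mathbb{P}^{r-1}$ contribute. Their total
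weight is
\[ \frac{1}{w_{1} + \cdots + w_{r}} \sum_{j=1}^{r} \prod_{i \neq j} \frac{1}{w_{i}}
   = \prod_{i=1}^{r} \frac{1}{w_{i}}. \]
The remaining components contribute the same factor on both sides, and \eqref{eqn:stringy} follows.

Let $O$ be a dense open set on which $X \dashrightarrow X'$ is an isomorphism. By Hironaka's
theorem, blowups of the above kind lead from $X$ and $X'$ to varieties $V$ and $V'$ in which the
complement of $O$ is a simple normal crossing divisor. By weak factorization
\cite[Theorem 0.3.1]{AKMW}, $V$ and $V'$ are joined by blowups and blowdowns whose centers are
smooth, miss $O$, and have normal crossings with its complement. Moreover every intermediate
variety $Y$ is projective over $V$ or over $V'$.

Give such a $Y$ the divisor $K_{Y/X}$ or $K_{Y/X'}$, according to which morphism is defined. By
K-equivalence, every divisorial valuation has the same discrepancy over $X$ and over $X'$. So the
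divisors on consecutive varieties are related as in \eqref{eqn:stringy}. Hence
$\ba(X, 0) = \ba(X', 0)$, as required.
$\Box$

\vspace{10pt}
\noindent
{\bf Proof of Theorem \ref{thm:B}}:

Let $W$ be a common resolution of $X$ and $X'$. The divisor $K_{W/X} - K_{W/X'}$ is nef over $X$,
and its negative has effective image in $X$. The negativity lemma \cite[Lemma 3.39]{KM} gives
$K_{W/X'} \geq K_{W/X}$, and by symmetry equality holds. So Theorem~\ref{thm:A} provides a chain
of charts from $\cE_{X}$ to $\cE_{X'}$. By Lemma~\ref{lem:dim} and the identity theorem, all of
them are atoms.

In each chart choose a path between the two points of adjacency. By Lemma~\ref{lem:continue},
$L_{X}$ continues along these paths to an $X$-calibration $\Sigma$ of $\cE_{X'}$. Set
\[ \bU = L_{X'}^{-1} \Sigma. \]
The exponential factors cancel. By Lemma~\ref{lem:dim} for $X'$, $\bU$ is a power series in $Q$
whose coefficients are formal Laurent series in $z$. It preserves parity and the pairing, and it
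intertwines $\nabla^{X}$ with $\nabla^{X'}$.

The $t$-components of the last condition say that $\bU$ is independent of $t$. The $Q$-components
show that $k + z^{-1} {\rm ad}\, \ell$ annihilates the part of $\bU$ of degree $k$ in $Q$. So $\bU$
is independent of $Q$, and then it commutes with each $\ell_{a}$. For the $z$-component, write
$z^{\mu} \, \bU \, z^{-\mu} = \sum_{j} U_{j} z^{j}$. The equation becomes
\[ j \, U_{j} = c_{1}(X') \, U_{j} - U_{j} \, c_{1}(X). \]
The operator on the right is nilpotent, so $U_{j} = 0$ for $j \neq 0$. Thus
$\bU = z^{-\mu} U_{0} z^{\mu}$ is a degree-preserving Laurent polynomial which commutes with
$c_{1}$. This proves (a) and (b).

By (a), $\bU 1 = c + O(z^{-1})$ for some number $c$. If $X \to S$ is birational, then $\ell^{m}$
has the same nonzero integral on $X$ and on $X'$. The identity
$(\bU(-z) 1, \, \ell^{m} \, \bU(z) 1) = (1, \ell^{m})$ gives $c^{2} = 1$. Changing the sign of one
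isomorphism in the chain if necessary, we obtain (c).

Finally, $\Sigma^{-1} \cE$ continues the family $\bT^{X}$ through the chain, and in the last chart
it equals $\bU^{-1} \bT^{X'}$.
$\Box$

\vspace{6pt}
The isomorphisms between adjacent charts may diverge in $z$, but they do not change the family
$\Sigma^{-1} \cE$. After the factor $e^{u/z}$ is removed, and modulo any fixed power of $Q$, this
family lies between $z^{N} H^{*}(X)[[z]]$ and $z^{-N} H^{*}(X)[[z]]$ for some $N$. So its
continuation is an ordinary analytic continuation in a finite dimensional Grassmannian.

\vspace{10pt}
\noindent
{\bf Proof of Theorem \ref{thm:C}}:

Take $S$ to be a point, keep only even cohomology, and remove the factors $e^{u/z}$. By the
preceding remark, $\Sigma^{-1} \cE$ defines a holomorphic map $\bT$ from the universal cover of
each $D$ in the chain to one fixed Grassmannian. These maps agree on the germs along which the
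charts are adjacent.

Let $g_{\lambda}$ act on $H^{2p} z^{k}$ by $\lambda^{p+k}$, and put
$\bT^{0} = \lim_{\lambda \to 0} g_{\lambda} \bT$. Outside a proper analytic subset, $\bT^{0}$ is
given by the Pl\"ucker coordinates of $\bT$ of the lowest weight that occurs. So it is holomorphic
and of constant rank on a connected dense open set. The rank is the same in all the charts, since
consecutive maps agree on a germ. By the constant rank theorem, the local images of $\bT^{0}$ are
submanifolds, and they are all analytic continuations of each other.

It remains to identify the two ends. Since $c_{1}(X) = 0$, the dimension constraint in
\eqref{eqn:L} shows that $g_{\lambda}$ acts on the family $\bT^{X}_{t}$ by
$t_{2p} \mapsto \lambda^{p-1} t_{2p}$. Hence in the first chart $\bT^{0}_{t} = \bT^{X}_{t_{2}}$.
Since $\bU$ commutes with $g_{\lambda}$, in the last chart
$\bT^{0}_{t} = \bU^{-1} \bT^{X'}_{t_{2}}$.

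Setting $z=1$ in each graded piece identifies $g_{\lambda}$-invariant lattices with flags in
$H^{ev}$. Under this identification $\bT^{X}_{t_{2}}$ becomes the flag $F_{\bullet}(t_{2})$, and
$\bU$ becomes $\bU|_{z=1}$. The two period maps are immersions, because the derivative of $F_{0}$
in a direction $\xi \in H^{2}$ is represented by $\xi \star 1 = \xi$. So the local images at the
two ends are germs of the two period images, and the theorem follows.
$\Box$

\end{document}
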